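\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ul}{\mathrm{ul}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Imag}{Im}
\allowdisplaybreaks

\begin{document}

\title[Soliton resolution for generic NLS]{Long-time asymptotics and soliton resolution for generic nonlinear Schr\"odinger equations}
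\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider large solutions of the Galilean invariant equation
\[
i\partial_tu+\Delta u=\big(g(|u|^2)+K*|u|^2\big)u,\qquad x\in\R^d,\quad d\ge3 .
\]
Here $g=g_0+h$, where $g_0$ is any smooth function with $g_0(0)=0$, and $(K,h)$ lies in a residual set of Schwartz functions, so that both may be arbitrarily small. Firstly, we prove that a nonzero bounded solution which neither receives nor emits radiation is a single soliton. In particular there are no breathers and no elastic collisions. Secondly, we deduce soliton resolution. Every sequence of times tending to infinity has a subsequence along which a bounded solution splits into finitely many separating solitons, a fixed free wave, and an error. The error tends to zero in $L^p$ for $2<p<2d/(d-2)$, and in $H^1$ when $d\ge5$. No integrability is used, and no symmetry, smallness, weight or spectral condition is imposed on the data. For saturable $g_0$ in dimensions three and five, all data in $H^1$ are covered.
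\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{General introduction}
This paper is about the long-time behavior of solutions to
\begin{equation}\label{NLS}
i\partial_tu+\Delta u=\cF(u):=\big(g(|u|^2)+K*|u|^2\big)u,\qquad (t,x)\in\R\times\R^d,\quad d\ge3 .
\end{equation}
The function $g$ is real and smooth with $g(0)=0$, and the kernel $K$ is real and even. A local self-interaction combined with a pair interaction is the usual mean-field description of Bose gases and of light in nonlocal media. Write $\rho=|u|^2$ and $G(\rho)=\int_0^\rho g$. The flow conserves the mass, momentum and energy
\[
\int\rho,\qquad \Imag\int\bar u\nabla u,\qquad \frac12\int|\nabla u|^2+\frac12\int G(\rho)+\frac14\int(K*\rho)\rho .
\]
It commutes with translations, phase rotations and Galilean boosts. A \emph{soliton} is a solution
\begin{equation}\label{soliton}
R(t,x)=e^{i(\omega t+v\cdot x/2-|v|^2t/4)}Q(x-vt),\qquad -\Delta Q+\omega Q+\cF(Q)=0,
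\end{equation}
with $0\ne Q\in H^1\cap L^\infty$. The profile $Q$ may be an excited state.

The soliton resolution conjecture predicts that a global solution eventually consists of solitons and radiation; see Soffer \cite{Sof} and Tao \cite{Tao09}. For the sine-Gordon equation, Chen, Liu and Lu \cite{CLL} proved it for generic data in weighted Sobolev spaces. Two features of their theorem motivate the present work. The proof rests on inverse scattering, which is lost under a general perturbation of the equation. And the resolution contains breathers, which are also the reason why asymptotic stability fails in the energy space. Breathers are believed to be an accident of integrability. Excluding them, along with every other localized and non-stationary motion, is the main obstacle to the conjecture for non-integrable equations.

We remove this obstacle for \eqref{NLS}. The genericity assumption is moved from the initial data to the equation.

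\subsection{Main results and related literature}
Fix $d\ge3$ and a real function $g_0\in C^\infty([0,\infty))$ with $g_0(0)=0$. Let
\[
\cX=\big\{(K,h)\in\mathcal S(\R^d;\R)\times\mathcal S(\R;\R):\ K\text{ is even},\ h(0)=0\big\},
\]
with the Schwartz topology. To $(K,h)\in\cX$ we associate equation \eqref{NLS} with $g=g_0+h$. Since $\cX$ is a Fr\'echet space, its residual subsets are dense.

\begin{definition}\label{def:adm}
A solution on a time interval is \emph{admissible} if it is bounded in $H^1(\R^d)$ and one of the following holds:
\begin{itemize}
\item[(A)] the solution is bounded in $L^\infty(\R^d)$;
\item[(B)] $d=3$ and $g_0'$ is bounded;
\item[(C)] $d=5$ and $z\mapsto g_0(|z|^2)z$ has bounded first and second derivatives on $\mathbb C$.
\end{itemize}
\end{definition}

\subsubsection{\bf Long-time asymptotics}

\begin{theorem}[Soliton resolution]\label{thm:res}
There is a residual set $\cX_0\subset\cX$ with the following property. Let $(K,h)\in\cX_0$, and let $u\in C([0,\infty);H^1)$ be an admissible solution of \eqref{NLS}. Then there exist $u_+\in H^1$ and $J_0\in\mathbb N$ such that every sequence $t_n\to\infty$ has a subsequence along which
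\begin{equation}\label{resolution}
u(t_n)=\sum_{j=1}^JR_j(0,\cdot-x_n^j)+e^{it_n\Delta}u_++\varepsilon_n .
\end{equation}
Here $0\le J\le J_0$, the $R_j$ are solitons, $|x_n^i-x_n^j|\to\infty$ for $i\neq j$, and
\begin{itemize}
\item[1.] $\varepsilon_n\to0$ in $L^p$ for every $2<p<\frac{2d}{d-2}$;
\item[2.] if $d\ge5$, then $\varepsilon_n\to0$ in $H^1$.
\end{itemize}
\end{theorem}

Since the sequence $t_n$ is arbitrary, this is a statement about all large times. The distance from $u(t)-e^{it\Delta}u_+$ to the sums of at most $J_0$ widely separated solitons tends to zero as $t\to\infty$.

\begin{corollary}
Let $d\in\{3,5\}$ and $g_0(\rho)=-\rho/(1+\rho)$. For $(K,h)\in\cX_0$, the resolution \eqref{resolution} holds for \emph{all} initial data in $H^1(\R^d)$.
\end{corollary}

Indeed $g$ is then bounded, so conservation of mass and energy makes every solution global and bounded in $H^1$; see \cite{Caz}. Case (B) also includes the focusing cubic nonlinearity $g_0(\rho)=-\rho$ in $\R^3$, for those solutions that stay bounded in $H^1$.

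\begin{remark}\label{rem:limits}
The theorem has three limitations. It does not identify any particular element of $\cX_0$, and it says nothing when $K=0$. In dimensions three and four we do not show that the error vanishes in $L^2$ or $H^1$. Finally, we do not show that $J$ and the $R_j$ are independent of the sequence. For the three-dimensional energy-critical wave equation, resolution with fixed profiles has recently been reported to fail \cite{CHS}.
\end{remark}

Soliton resolution is known for a number of integrable equations. Besides \cite{CLL} we mention the cubic Schr\"odinger equation on the line \cite{BJM}, the modified KdV equation \cite{CL}, the Calogero--Moser equation \cite{KK} and the Benjamin--Ono equation \cite{GGM}. Outside the integrable class, the main results concern energy-critical wave equations. These are either symmetric \cite{DKM,JL} or hold along one sequence of times \cite{DJKM}.

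For non-integrable Schr\"odinger equations with large data, the closest result is due to Tao \cite{Tao07}. For $d\ge5$ and suitable local nonlinearities, he proved that a bounded solution is a free wave plus finitely many translates of elements of a compact invariant set. Whether that set consists of solitons was left open. Decompositions into a free wave and a weakly localized part are given in \cite{Tao04,LS}, again without identifying the localized part. See \cite{HJW} for a recent account. To our knowledge, Theorem \ref{thm:res} is the first result in which the localized parts of all bounded solutions of a non-integrable, translation invariant Schr\"odinger equation with solitons are shown to be solitons.

\subsubsection{\bf Rigidity of non-radiative solutions}
We call an admissible solution defined for all $t\in\R$ \emph{non-radiative} if
\[
e^{-it\Delta}u(t)\rightharpoonup0\quad\text{in }H^1,\qquad\text{both as }t\to+\infty\text{ and as }t\to-\infty .
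\]
No compactness is assumed.

\begin{theorem}[Rigidity]\label{thm:rig}
If $(K,h)\in\cX_0$, then every nonzero non-radiative solution of \eqref{NLS} is a soliton.
\end{theorem}

A solution whose orbit is precompact in $H^1$ modulo translations is non-radiative, by the dispersive estimate. So is a solution that converges to a finite sum of solitons in each time direction. This gives the following.

\begin{corollary}
For $(K,h)\in\cX_0$, equation \eqref{NLS} has no admissible breathers, periodic or not. No admissible solution other than a soliton converges in $H^1$ to a nonzero sum of solitons both as $t\to+\infty$ and as $t\to-\infty$.
\end{corollary}

Komech has conjectured that the solutions of a generic invariant Hamiltonian equation converge to its stationary orbits; see \cite{KoKop}. This is known for nonlinearities concentrated at a point \cite{KoKo} and for related models. Theorem \ref{thm:rig} is the rigidity statement behind that conjecture for the class \eqref{NLS}. The principle that a generic perturbation makes a bound state radiate goes back to Sigal \cite{Sig} and to Soffer and Weinstein \cite{SW}. Their arguments start from a periodic or quasi-periodic solution and its linearization. Here nothing is known about the solution in advance.

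\subsection{Some discussions}
\begin{itemize}
\item[1.] The solution is not followed under a perturbation of the equation. Instead we use Fort's theorem \cite{Fort}, a standard tool in generic dynamics. At a generic $(K,h)$, \emph{every} non-radiative solution has a non-radiative neighbor for \emph{every} nearby equation. It therefore suffices to find one nearby equation for which no such neighbor exists.

\smallskip
\item[2.] We add to $g$ a ripple $\epsilon\beta(\rho)\cos(N\Lambda(\rho))$ with $\epsilon=N^{-k}$. It creates a wave $e^{iN\Phi}$, where $\Phi=\Lambda(|u|^2)$. This wave has space frequency $N\nabla\Phi$ and time frequency $N\partial_t\Phi$. Free waves of time frequency $N$ have space frequency $\sqrt N$. So radiation is emitted where the spatial gradient of a phase vanishes and its time derivative does not.

\smallskip
\item[3.] One phase tests only the critical points of $\rho$. We use $K$ to bring together the waves created at three different points $x_1,x_2,x_3$. Their product radiates if $\sum\nabla\Phi(x_i)=0$ and $\sum\partial_t\Phi(x_i)\ne0$. Such a triple exists unless $\rho$ moves by translations. The emission is of order $\epsilon^6$, and its leading coefficient is an explicit nonzero product.
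\end{itemize}

Several tools are borrowed. The smoothing and double Duhamel arguments of Sections \ref{sec:nr} and \ref{sec:res} are variants of those in \cite{Tao04,Tao07}. The wave calculus is that of multiphase geometric optics \cite{JMR}. Creating a new singularity from three interacting waves is an idea of Rauch and Reed \cite{RR}, which was later used for inverse problems \cite{KLU}.

\subsection{Notations}
\begin{itemize}
\item[1.] $\cP=i\partial_t+\Delta$, and $\cG_\pm F(t)=-i\int_{\pm\infty}^te^{i(t-s)\Delta}F(s)\,ds$.
\item[2.] $\nabla$ and $D^2$ act in $x$ only, while $\partial^\alpha$ acts in $(t,x)$. We write $\la x\ra=(1+|x|^2)^{1/2}$.
\item[3.] $P_\lambda$, $\lambda=1,2,4,\dots$, are the Littlewood--Paley projections in $x$, and $P_1$ contains all low frequencies.
\item[4.] The \emph{local smoothing} estimate \cite{CS} is used in the following form. If $m\in C_c^\infty(\R^d\setminus\{0\})$, $\lambda\ge1$ and $B$ is a ball of fixed radius, then
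\begin{equation}\label{kato}
\|e^{it\Delta}m(D/\lambda)f\|_{L^2(\R\times B)}\lesssim\lambda^{-1/2}\|f\|_{L^2}.
\end{equation}
\end{itemize}

\subsection{Organization of the paper}
The proof of Theorem \ref{thm:rig} has five steps.

The first step (Section \ref{sec:nr}) shows that non-radiative solutions are smooth, and defines $\cX_0$. The second (Section \ref{sec:triple}) finds the three points. The third (Section \ref{sec:waves}) perturbs the equation and computes the waves which the perturbation creates. The fourth (Section \ref{sec:emission}) shows that the perturbed solution must radiate. The fifth (Section \ref{sec:rig}) shows that a solution whose density moves by translations is a soliton.

Theorem \ref{thm:res} is proved in Section \ref{sec:res}. Appendix \ref{app} shows that non-radiative solutions are bounded in cases (B) and (C).

\section{Non-radiative Solutions}\label{sec:nr}

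\subsection{Limits of bounded solutions}
For an admissible solution, $\cF(u)$ is bounded in $L^1$ and $\partial_tu$ is bounded in $H^{-1}$. If $s$ and $s'$ lie on the same side of $t$, Duhamel's formula and the dispersive estimate give
\begin{equation}\label{disp}
\big\|e^{i(t-s)\Delta}u(s)-e^{i(t-s')\Delta}u(s')\big\|_{L^\infty}\le C\min(|t-s|,|t-s'|)^{1-d/2}.
\end{equation}
The constant depends only on the $L^1$ bound. Hence a global admissible solution is non-radiative if and only if
\begin{equation}\label{nr}
\|e^{i(t-s)\Delta}u(s)\|_{L^\infty}\le C|t-s|^{1-d/2}\qquad\text{for all }s\neq t .
\end{equation}
In that case
\begin{equation}\label{duhamel}
u=\cG_+\cF(u)=\cG_-\cF(u),
\end{equation}
with weakly convergent integrals. Note that \eqref{nr} passes to weak limits.

\begin{lemma}\label{lem:limits}
Let $u$ be admissible on $[0,\infty)$. Then $e^{-it\Delta}u(t)$ has a weak limit $u_+\in H^1$ as $t\to\infty$. If $t_n\to\infty$ and $x_n\in\R^d$, then a subsequence of $u(t_n+t,x_n+\cdot)$ converges to a non-radiative solution, weakly in $H^1$ and strongly in $L^2_{loc}$, locally uniformly in $t$.
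\end{lemma}

\begin{proof}
The first claim follows from \eqref{disp} with $t=0$. A limit solution exists by the Arzel\`a--Ascoli theorem. The convolution passes to the limit because $K$ decays and the mass is bounded.

Apply \eqref{disp} at the times $t_n+t$ and $t_n+s$. Take $s'=\infty$ if $s>t$, and $s'=0$ if $s<t$. The second term is then $e^{i(t_n+t)\Delta}f$ with $f=u_+$ or $f=u(0)$. It tends to zero in $L^p$ for $2<p<2d/(d-2)$, so its translates tend weakly to zero. This gives \eqref{nr} for the limit.
\end{proof}

\subsection{Smoothing}
Let $\cW$ be the set of functions $w\ge0$ on $\R^{1+d}$ such that
\[
\|w\|_{L_t^\infty(L^2\cap L^\infty)}\le1,\qquad\|w(\cdot+z)-w\|_{L^\infty_tL^2_x}\le|z|^{1/2}\quad(z\in\R^{1+d}).
\]
This set is convex and translation invariant. If $u$ is a bounded admissible solution, a constant multiple of $|u|$ lies in $\cW$. Put
\[
\|f\|_*=\sup_\tau\|f\|_{L^2([\tau,\tau+1]\times\R^d)},\qquad\|f\|_X=\sup_{w\in\cW}\|wf\|_* .
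\]
Let $\|F\|_Y$ be the infimum of $\int\|f_\alpha\|_*\,d\alpha$ over all representations $F=\int w_\alpha f_\alpha\,d\alpha$ with $w_\alpha\in\cW$. Convolution with an $L^1$ function is bounded on $X$ and on $Y$. If $|F|\le w^2|f|$ with $w\in\cW$, then $\|F\|_Y\le\|f\|_X$.

\begin{lemma}\label{lem:linear}
There is $c_0>0$ such that, for $m\in C_c^\infty(\R^d\setminus\{0\})$ and $\lambda\ge1$,
\[
\|\cG_\pm m(D/\lambda)F\|_X\lesssim\lambda^{-c_0}\|F\|_Y .
\]
\end{lemma}

\begin{proof}
Let $I$ be a unit interval and $w\in\cW$. Write $w=w_1+w_2$, where $w_1$ is a space-time mollification of $w$ at scale $1/\mu$. Summing over unit cubes $B$, we have
\[
\sum_B\sup_{I\times B}w_1^2\lesssim\mu^{d+1},\qquad\|w_2\|_{L^\infty_tL^{2d}_x}\lesssim\mu^{-1/(2d)} .
\]
Use \eqref{kato} for $w_1$, and the $L^4_tL_x^{2d/(d-1)}$ Strichartz estimate for $w_2$. With $\mu=\lambda^{1/(2d+2)}$ we get, for some $c>0$,
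\[
\|w\,e^{it\Delta}m(D/\lambda)f\|_{L^2(I\times\R^d)}\lesssim\lambda^{-c}\|f\|_{L^2}.
\]
Now let $F=w'f$ with $w'\in\cW$, and cut $F$ into unit time intervals. By Minkowski's inequality, each piece contributes $O(\lambda^{-c}\|f\|_*)$ to the $L^2(I\times\R^d)$ norm of $w\,\cG_\pm m(D/\lambda)F$. By the dispersive estimate, a piece at distance $j\ge1$ from $I$ contributes $O(j^{-d/2}\|f\|_*)$. Finally, $\sum_j\min(\lambda^{-c},j^{-3/2})\lesssim\lambda^{-c/3}$.
\end{proof}

\begin{proposition}\label{prop:smooth}
Let $u$ be a non-radiative solution such that $\|u\|_{L^\infty_tH^1}$, $\|u\|_{L^\infty_{t,x}}$ and $\|K\|_{L^1}$ are at most $n$.
\begin{itemize}
\item[(i)] For every $m$ there is $k$ such that $\|u\|_{C^m_b(\R^{1+d})}$ is bounded in terms of $n$, $m$ and $\|g\|_{C^k([0,n^2])}$.
\item[(ii)] Suppose that $K$ is supported in $|x|\le n$. Suppose also that $g(|u|^2)=\tilde g(|u|^2)$ for $|x|\ge n\la t\ra$, where $\tilde g$ is smooth and $\tilde g(0)=0$. Then for every $M$ there are $R$ and $C$, depending only on $n$, $M$, $\tilde g$ and $\|g\|_{C^1([0,n^2])}$, such that
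\[
\|\nabla^ju\|_{L^2([-1,1]\times B(y,1))}\le C\qquad\text{for }j\le M,\ |y|\ge R .
\]
\end{itemize}
\end{proposition}

\begin{proof}
(i) Put $a_\lambda=\|P_\lambda u\|_X\lesssim\lambda^{-1}$. The nonlinearity is an integrable superposition of terms $H(\mathbf u)$, where $\mathbf u=(u,u(\cdot-b))$ and $H$ is smooth and vanishes to third order at $0$. We use Meyer's telescoping series \cite{Mey},
\[
H(\mathbf u)=\sum_\mu m_\mu P_\mu\mathbf u,\qquad m_\mu=\int_0^1H'(P_{<\mu}\mathbf u+sP_\mu\mathbf u)\,ds .
\]
Let $w_\mu=\mu^d\la\mu\,\cdot\ra^{-d-1}*|\mathbf u|$. It is a bounded multiple of an element of $\cW$, and $|\nabla^jm_\mu|\lesssim\mu^jw_\mu^2$. Hence
\[
\|\nabla^j(m_\mu P_\mu\mathbf u)\|_Y\lesssim\mu^ja_\mu .
\]
Take $j=M$ for $\mu\le\lambda$ and $j=0$ for $\mu>\lambda$. By \eqref{duhamel} and Lemma \ref{lem:linear},
\begin{equation}\label{iter}
a_\lambda\lesssim\lambda^{-c_0}\sum_\mu\min\big(1,(\mu/\lambda)^M\big)a_\mu\qquad(\lambda\ge2).
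\end{equation}
The constant involves only finitely many derivatives of $g$. Iterating gives $a_\lambda\lesssim\lambda^{-M}$.

Testing with bump functions $w$, we find that $u$ is bounded in $L^2_tH_x^{M-1}$ on unit space-time cubes. The equation then controls time derivatives. Sobolev embedding gives (i) when $M$ is large.

(ii) Let $\Omega_A=\{|x|\ge A\la t\ra\}$ and $a_\lambda(A)=\|1_{\Omega_A}P_\lambda u\|_X$. We claim that there is $C_1$ such that, for $A\ge10n$, $\lambda\ge C_1A$ and every $M$,
\begin{equation}\label{iter2}
a_\lambda(C_1A)\lesssim\lambda^{-c_0}\sum_\mu\min\big(1,(\mu/\lambda)^M\big)\big(a_\mu(A)+\mu^{-M}\big)+\lambda^{-M}.
\end{equation}
The implied constant may depend on $A$ and $M$, but on $g$ only through $\tilde g$ and the $C^1$ norm. Finitely many iterations of \eqref{iter2}, with increasing $A$, prove (ii).

Split $P_\lambda\cF(u)$ into its parts in $\Omega_{2A}$ and outside $\Omega_{2A}$. Up to errors $O(\lambda^{-M})$ in the source, the first part involves only $\tilde g$ and the values of $u$ in $\Omega_A$. This is because the kernel of $P_\mu$ is $O(\mu^{-\infty})$ away from the origin and $K$ has bounded support. The proof of (i) bounds its contribution by the right side of \eqref{iter2}, for either of $\cG_\pm$.

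For the second part, cover $\Omega_{C_1A}$ by finitely many narrow cones around unit vectors $e$. In each cone write $P_\lambda=(m_++m_-)(D/\lambda)P_\lambda$, where $\pm\xi\cdot e\ge-|\xi|/4$ on the support of $m_\pm$. Use $\cG_\pm$ for $m_\pm$. Let $(t,x)$ lie in the cone, let $(s,y)\notin\Omega_{2A}$ with $\pm(s-t)\ge0$, and let $\xi/\lambda$ lie in the support of $m_\pm$. If $C_1$ is large, then
\[
|x+2(s-t)\xi-y|\gtrsim1+\lambda|s-t| .
\]
By non-stationary phase, the kernel of $e^{i(t-s)\Delta}m_\pm(D/\lambda)$ between these points is $O(\lambda^{-M}\la s-t\ra^{-2})$. Since $\cF(u)$ is bounded in $L^1$, the contribution is $O(\lambda^{-M})$.
\end{proof}

\subsection{The residual set}
For $n\in\mathbb N$ and rational $c>0$, let $\cN_{n,c}(K,h)$ be the set of non-radiative solutions such that
\[
\|u\|_{L_t^\infty H^1}\le n,\qquad\|u\|_{L^\infty_{t,x}}\le n,\qquad|u(t,x)|^2\le c\quad\text{for }|x|\ge n\la t\ra .
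\]

\begin{lemma}\label{lem:fort}
\begin{itemize}
\item[(i)] For each $c$, a bounded non-radiative solution lies in $\cN_{n,c}$ for all large $n$.
\item[(ii)] There is a residual set $\cX_0\subset\cX$ with the following property. Let $(K,h)\in\cX_0$ and $u\in\cN_{n,c}(K,h)$, and let $\mathcal U$ be a neighborhood of $u$ in $C^3_{loc}(\R^{1+d})$. Then $\cN_{n,c}(K',h')$ meets $\mathcal U$ for all $(K',h')$ in some neighborhood of $(K,h)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) We have $\partial_t\rho=-2\nabla\cdot\Imag(\bar u\nabla u)$. So the mass outside a smoothly truncated ball of radius $R$ changes at rate $O(1/R)$. Taking $R\simeq n\la t\ra$, we see that the mass in $|x|\ge n\la t\ra/2$ tends to zero as $n\to\infty$, uniformly in $t$. The $C^1_b$ bound of Proposition \ref{prop:smooth} turns this into a pointwise bound.

(ii) Let $(K_j,h_j)\to(K,h)$ and $u_j\in\cN_{n,c}(K_j,h_j)$. By Proposition \ref{prop:smooth} and \eqref{nr}, a subsequence converges in $C^3_{loc}$ to an element of $\cN_{n,c}(K,h)$. Thus $\cN_{n,c}$ is an upper semicontinuous map from $\cX$ to the nonempty compact subsets of a metric space. Fort's theorem \cite{Fort} states that such a map is also lower semicontinuous at each point of a residual set. Intersect these sets over $n$ and $c$.
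\end{proof}

This is the set $\cX_0$ of Theorems \ref{thm:res} and \ref{thm:rig}. The next three sections prove the following.

\begin{proposition}\label{prop:main}
Let $(K,h)\in\cX_0$, and let $u^\circ\not\equiv0$ be a bounded non-radiative solution with density $\rho^\circ$. For every $t$ there is $v\in\R^d$ such that $\partial_t\rho^\circ+v\cdot\nabla\rho^\circ=0$ at all points $(t,x)$ where $\nabla\rho^\circ\ne0$.
\end{proposition}

We argue by contradiction. After a time translation, the conclusion fails at $t=0$. Put
\[
f=\rho^\circ(0,\cdot),\qquad\dot f=\partial_t\rho^\circ(0,\cdot).
\]
These functions are smooth. Also $f\ge0$, $f\not\equiv0$, and $f$ tends to zero at infinity.

\section{The Resonant Triple}\label{sec:triple}

\begin{lemma}\label{lem:triple}
There exist a finite union $\mathcal J\subset(0,\infty)$ of compact intervals of regular values of $f$, a smooth function $\Lambda$ whose derivative is locally constant and positive near $\mathcal J$, and points $x_1,x_2,x_3$ with $f(x_i)$ in the interior of $\mathcal J$, such that the following holds. Put $\Phi=\Lambda(f)$, $Z=f^{-1}(\mathcal J)$ and $p_i=\nabla\Phi(x_i)$.
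\begin{itemize}
\item[(T1)] $p_1+p_2+p_3=0$, and any two of the $p_i$ are linearly independent.
\item[(T2)] $\sum_i\Lambda'(f(x_i))\dot f(x_i)\ne0$.
\item[(T3)] Let $\nu\in\{\pm1\}$, $\varsigma\in\{\pm1\}^3$ and $y\in\R^d$ satisfy $y+\nu x_i\in Z$ and $\varsigma_i\nabla\Phi(y+\nu x_i)=p_i$ for $i=1,2,3$. Then $\sum_i\varsigma_iD^2\Phi(y+\nu x_i)$ is invertible.
\item[(T4)] If $2x_3-x_1\in Z$, then $\nabla\Phi(2x_3-x_1)\ne\pm p_1$.
\end{itemize}
\end{lemma}

\begin{proof}
By Sard's theorem, the positive critical values of $f$ form a relatively closed null subset of $(0,\infty)$. Hence $f(x)$ is a regular value for almost every non-critical point $x$.

\emph{Step 1: two points with opposite gradients.} Take a closed ball that contains a maximum point of $f$ and on whose boundary $f<\max f$. For small $p$, the functions $f(x)-p\cdot x$ and $f(x)+p\cdot x$ attain their maxima over the ball at interior points $z_1$ and $z_2$. Choose $p\ne0$ so that $\pm p$ are regular values of $\nabla f$. Then
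\[
\nabla f(z_1)=p=-\nabla f(z_2),\qquad A_i:=D^2f(z_i)<0 .
\]
These relations define $z_1$ and $z_2$ as smooth functions of $p$ on an open set. The maps $z_1$, $z_2$ and $z_1-z_2$ have the invertible derivatives $A_1^{-1}$, $-A_2^{-1}$ and $A_1^{-1}+A_2^{-1}$. By avoiding a null set of $p$, we can therefore arrange the following.
\begin{itemize}
\item[(a)] $\pm p$ are regular values of $\nabla f$, and $f(z_1),f(z_2)$ are regular values of $f$.
\item[(b)] The set where $\nabla f$ is a nonzero multiple of $p$ is null. (This excludes only countably many directions.)
\item[(c)] $\pm(z_1-z_2)$ are regular values of $(y_1,y_2)\mapsto y_1-y_2$ on each of the two $d$-dimensional manifolds
\[
\big\{\nabla f(y_1)\pm\nabla f(y_2)=0,\ \det D^2f(y_1)\ne0,\ \det D^2f(y_2)\neq0\big\}.
\]
\end{itemize}
Suppose that $y_1-y_2=\pm(z_1-z_2)$ and $\varsigma_1\nabla f(y_1)=p=-\varsigma_2\nabla f(y_2)$. We claim that
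\begin{equation}\label{pair}
\varsigma_1D^2f(y_1)+\varsigma_2D^2f(y_2)\quad\text{is invertible.}
\end{equation}
By (a), the pair $(y_1,y_2)$ lies on one of the two manifolds. A null vector $e$ of the matrix would give a tangent vector $(e,e)$ on which the differential of $y_1-y_2$ vanishes. This contradicts (c).

\emph{Step 2: the third point.} Let $z(q)$ be the local inverse of $\nabla f$ with $z(-p)=z_2$. Let $v$ be the gradient of $q\mapsto-\dot f(z(q))$ at $q=-p$. By assumption, $\dot f+v\cdot\nabla f\ne0$ on a nonempty open set of non-critical points. Avoiding null sets, we choose $x_3$ in this set so that
\begin{itemize}
\item $f(x_3)$ is a regular value, different from $f(z_1)$ and $f(z_2)$;
\item $\nabla f(x_3)$ is not parallel to $p$;
\item $\nabla f(2x_3-z_1)\ne\pm p$.
\end{itemize}
Let $\mathcal J=\mathcal J'\cup\mathcal J''$, where $\mathcal J'$ and $\mathcal J''$ are disjoint small closed neighborhoods of $\{f(z_1),f(z_2)\}$ and of $f(x_3)$. For small $s>0$, let $\Lambda'=1$ near $\mathcal J'$ and $\Lambda'=s$ near $\mathcal J''$. Set
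\[
x_1=z_1,\qquad x_2=z\big(-p-s\nabla f(x_3)\big).
\]
Then (T1) holds. The sum in (T2) equals
\[
\dot f(z_1)+\dot f(z_2)+s(\dot f+v\cdot\nabla f)(x_3)+O(s^2),
\]
which is nonzero for small $s>0$.

\emph{Step 3: non-degeneracy.} On $f^{-1}(\mathcal J'')$, both $\nabla\Phi$ and $D^2\Phi$ are $O(s)$. On $f^{-1}(\mathcal J')$, $|\nabla\Phi|$ is bounded below independently of $s$. This gives (T4) for small $s$.

In (T3), it follows that $y+\nu x_1$ and $y+\nu x_2$ lie in $f^{-1}(\mathcal J')$, and that $y+\nu x_3$ lies in $f^{-1}(\mathcal J'')$. If (T3) failed along a sequence $s\to0$, a limit point would contradict \eqref{pair}.
\end{proof}

\section{The Perturbed Equation}\label{sec:waves}

\subsection{Choice of the perturbation}\label{sub:choice}
Define
\[
\Psi_{\nu,\varsigma}(y)=\sum_i\varsigma_i\Phi(y+\nu x_i),\qquad\Psi=\Psi_{1,(1,1,1)} .
\]
Let $\cC$ be the set of triples $(\nu,\varsigma,y)$ as in (T3). For each of them, $y$ is a non-degenerate critical point of $\Psi_{\nu,\varsigma}$. Since $Z$ is compact, $\cC$ is finite. It contains $(1,(1,1,1),0)$.

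Suppose that $(\nu,\varsigma,y)\in\cC$ and $y+\nu x_l=x_3$. Then $l=3$ by (T1), and $\nu=1$ by (T4). Hence
\begin{equation}\label{alone}
y+\nu x_l=x_3\quad\text{only for }l=3\text{ and }(\nu,\varsigma,y)=(1,(1,1,1),0).
\end{equation}
For each element of $\cC$, fix a ball around $y$ on which $\nabla\Psi_{\nu,\varsigma}$ is a diffeomorphism. Take the balls so small that their translates by $\nu x_l$ stay away from the one centered at $x_3$.

Write $p\approx q$ if $|p-q|\le10\delta_0$. By compactness we can fix $\delta_0>0$ so small that:
\begin{itemize}
\item[(P1)] $|\nabla\Phi|>100\delta_0$ on $Z$, and distinct vectors $\sum j_ip_i$ with integers $|j_i|\le3$ are more than $100\delta_0$ apart;
\item[(P2)] if $y+\nu x_i\in Z$ and $\varsigma_i\nabla\Phi(y+\nu x_i)\approx p_i$ for all $i$, then $y$ lies in the ball of an element $(\nu,\varsigma,\cdot)$ of $\cC$.
\end{itemize}
We may assume that these properties persist when $\Phi$ is slightly changed in $C^2$.

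Let $\varkappa_i\in C_c^\infty(\R^d)$ be real and even, supported within $\delta_0$ of $\pm p_i$, and equal to $1$ within $\delta_0/2$ of $\pm p_i$. Let $\beta$ be a smooth cutoff supported in the interior of $\mathcal J$ and equal to $1$ near the three values $f(x_i)$. Choose $R_0\ge1$ with $Z\subset B(0,R_0)$.

Now replace $\Phi$ by $\Lambda(\rho^\circ(t,\cdot))$, for $|t|\le t_1$ with $0<t_1<1$ small. The properties above persist. The function $\Psi(t,\cdot)$ has a non-degenerate critical point $y_*(t)$ near $0$, at which $\partial_t\Psi\ne0$ by (T2).

A smooth solution of $\cP u=Vu$ with $V$ bounded, which vanishes on $I\times O$ for a nonempty open set $O$, vanishes on $I\times\R^d$ \cite{Isa}. We can therefore choose $|t_0|<t_1$ and $|x_*|>100R_0$ such that
\begin{equation}\label{farpoint}
u^\circ(t_0,x_*+y_*(t_0))\ne0 .
\end{equation}
Put $b_i=x_*-x_i$.

Fix a rational $0<c<\min\mathcal J$, and $n$ with $u^\circ\in\cN_{n,c}(K,h)$. Let $\mathcal U$ be a $C^3_{loc}$ neighborhood of $u^\circ$. We take it so small that all the properties above, including \eqref{farpoint}, hold uniformly for the elements of $\mathcal U$. We also require that $\beta(|u(t,\cdot)|^2)$ be supported in the interior of $Z$, for $|t|\le t_1$ and all $u\in\mathcal U$ with $|u|^2\le c$ on $|x|\ge n\la t\ra$.

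Lemma \ref{lem:fort} provides a neighborhood of $(K,h)$. It contains a pair $(K',h)$ with $K'$ compactly supported. Let $\chi_0\in C_c^\infty(\R^d)$ be real, even and equal to $1$ near $0$. For $\epsilon=N^{-k}$, set
\begin{align*}
h_N(\rho)&=h(\rho)+\epsilon\beta(\rho)\cos(N\Lambda(\rho)),\\
K_N&=K'+\epsilon\mathsf K_N,\qquad\mathsf K_N(x)=\sum_{i=1}^3\sum_\pm\chi_0(x\mp b_i)N^d\check\varkappa_i\big(N(x\mp b_i)\big).
\end{align*}
We call the last term of $h_N$ the \emph{ripple}.

The neighborhood is defined by finitely many seminorms. So we can fix $k\ge d+9$ such that $(K_N,h_N)$ lies in it for all large $N$. We obtain solutions
\[
u=u_N\in\cN_{n,c}(K_N,h_N)\cap\mathcal U,\qquad\cP u=\cF_N(u).
\]
The kernels $K_N$ are bounded in $L^1$ and supported in a fixed ball. The ripple vanishes for $|x|\ge n\la t\ra$. Hence, if $k$ is large, Proposition \ref{prop:smooth} gives two bounds which are uniform in $N$:
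\begin{itemize}
\item[(R1)] $u$ is bounded in $C_b^{30}(\R^{1+d})$;
\item[(R2)] for every $M$ there is $R$ such that the derivatives $\nabla^ju$, $j\le M$, are bounded in $L^2([-1,1]\times B(y,1))$ for $|y|\ge R$.
\end{itemize}
From now on $N\to\infty$, and implied constants do not depend on $N$. We work on a small time interval $I\ni t_0$, which will be shrunk finitely many times. Put
\[
\delta=\frac1{100d},\qquad\sigma=\epsilon^6N^{-9}.
\]
A quantity of size $O(\sigma N^{-d})$ is called \emph{negligible}. For example, $\epsilon^7$ is negligible.

\subsection{Waves}
A function $A=A_N$ is \emph{$\theta$-slow} if $|\partial^\alpha A|\le C_\alpha N^{\theta|\alpha|}$ for all $\alpha$. It is \emph{slow} if it is $\theta$-slow for some $\theta\in[\frac15,\frac14)$.

Let $\Pi_\theta$ be a smooth space-time Fourier cutoff, equal to $1$ for $|(\tau,\xi)|\le N^\theta$ and to $0$ for $|(\tau,\xi)|\geq2N^\theta$. By (R1),
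\begin{equation}\label{moll}
\|u-\Pi_\theta u\|_{C^3_b}\lesssim N^{-5}\qquad(\theta\ge1/5).
\end{equation}
Put $u^\flat=\Pi_{1/5}u$. From now on,
\[
\Phi=\Lambda(|u^\flat|^2),
\]
and $\Psi_{\nu,\varsigma}$, $\Psi$ and $y_*$ refer to this function. Its derivatives of order at most $3$ are slow, and it has the properties listed in Section \ref{sub:choice}.

A \emph{wave of size $\mu$} is a function $\mu Ae^{iN\varphi}$. Here $\varphi$ is a nonzero integer combination of translates of $\Phi$, and $A$ is slow and supported in a fixed ball. The wave is \emph{non-critical} if $|\nabla\varphi|\gtrsim1$ on the support of $A$. We use three operations.

\smallskip
\emph{(O1) Inverting $\cP$.} We have
\[
e^{-iN\varphi}\cP(Be^{iN\varphi})=-N^2|\nabla\varphi|^2B+N\big(2i\nabla\varphi\cdot\nabla+i\Delta\varphi-\partial_t\varphi\big)B+\cP B .
\]
For a non-critical wave, a finite Neumann series solves $\cP W=\mu Ae^{iN\varphi}$ up to a negligible error. We call $W$ the \emph{response}. It is a wave with the same phase and no larger support, and its amplitude is
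\[
-\mu N^{-2}\big(A|\nabla\varphi|^{-2}+O(N^{-1/2})\big).
\]
The series also works if $A$ is only $(\frac12-\delta)$-slow and $|\nabla\varphi|\gtrsim N^{-1/2+\delta}$ on its support. Each step then gains $N^{-2\delta}$. The response has size $\mu N^{-1}$ and a $(\frac12-\delta)$-slow amplitude.

\smallskip
\emph{(O2) Convolution with $K'$.} This preserves slow functions. In both situations of (O1), repeated integration by parts shows that the convolution of $K'$ with the wave is negligible.

\smallskip
\emph{(O3) Shifts.} Up to negligible errors, $\mathsf K_N*$ is the sum over $i$ and $\pm$ of the multiplier $\varkappa_i(D/N)$ followed by translation by $\pm b_i$. It annihilates slow functions, up to such errors. By the standard expansion of a multiplier on an oscillating function,
\[
\varkappa_i(D/N)(Ae^{iN\varphi})=\tilde Ae^{iN\varphi}+\text{negligible},\qquad\tilde A=\varkappa_i(\nabla\varphi)A+O(N^{-1/2}).
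\]
Here $\tilde A$ is slow and is supported where both $A$ and $\varkappa_i(\nabla\varphi)$ are. We call the translates of this wave by $\pm b_i$ its \emph{shifts with index $i$}.

\subsection{The expansion}
Let $\vartheta\in C_c^\infty(\R^d)$ be even and equal to $1$ near $0$.

\begin{proposition}\label{prop:exp}
Let $a_0,a_1,\dots$ be slow functions such that each $N^2(a_j-u^\flat)$ is slow. There are functions $W_0=0,W_1,\dots$, supported in a fixed ball and of size $O(\epsilon)$, with $W_{j+1}$ depending only on $a_0,\dots,a_j$, such that
\begin{equation}\label{expansion}
\cF_N(a_j+W_j)-\cP W_{j+1}=\text{\rm slow}+S_j+O_{L^\infty}\big(\sigma N^{-(1/2-\delta)d}\big).
\end{equation}
The source $S_j$ is a finite sum of terms
\[
\sigma\,\vartheta(N^{1/2-\delta}\nabla\varphi)\,Ae^{iN\varphi},\qquad A\text{ is }(\tfrac12-\delta)\text{-slow}.
\]
At each time, its support lies in a fixed ball and has measure $O(N^{-(1/2-\delta)d})$.

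For $j\ge4$ we have $S_j=S^++S^-+S'$. The terms $S^\pm$ have the phases $\pm\Psi(t,x-x_3)$ and are supported near $x_3+y_*(t)$. The support of $S'$ stays at distance $\gtrsim1$ from theirs. The amplitudes of $S^\pm$ are $A_0^\pm+O(N^{-1/2})$, where $A_0^\pm$ is bounded in $C^1$ and $|A_0^\pm|\gtrsim1$ at $x_3+y_*(t)$.
\end{proposition}

\begin{proof}
\emph{Step 1: the scheme.} Write $a=a_j$ and $W=W_j$, and expand $\cF_N(a+W)$ by Taylor's formula in $W$ and $\overline W$. Since $N(\Lambda(|a|^2)-\Phi)$ is slow, the $l$-th derivative of the ripple at $a$ is a sum of waves of size $\epsilon N^l$. They have phases $\pm\Phi$ and are supported in $Z$.

The \emph{degree} of a term is the number of explicit factors $\epsilon$ in it. Each ripple and each shift adds one. Inductively, a term of degree $m$ in the expansion has size at most $\epsilon^m$, because the factor $N^{-2}$ in each response outweighs the factor $N$ from differentiating the ripple. Terms of degree at least $7$ are negligible, and we discard them. A term whose phases cancel is slow.

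What remains is a finite sum of waves. We let $W_{j+1}$ be the sum of their responses. For a wave which may be critical, we first put its product with $\vartheta(N^{1/2-\delta}\nabla\varphi)$ into $S_j$, and take the response to the rest.

\smallskip
\emph{Step 2: the waves that occur.} Say that a wave lies in \emph{zone} $\nu\in\mathbb Z$ if it is supported in $|x-\nu x_*|\le10R_0$. Waves in different zones have zero product, and a shift moves a wave to an adjacent zone. Waves of degree $1$ lie in zone $0$, have phase $\pm\Phi$ and are supported in $Z$. Waves outside zone $0$ have degree at least $2$, with equality only for shifts of waves of degree $1$ and terms linear in them.

Call a wave \emph{simple of kind $(\nu,i)$} if it has phase $\varphi=m\Phi(t,x-\nu b_i)$ with $m\neq0$ and is supported in $Z+\nu b_i$. If $\nu\ne0$, we require in addition that $\nabla\varphi\approx jp_i$ on its support, for an integer $j\ne0$. For $\nu=0$ the index $i$ plays no role. Simple waves are non-critical.

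By (P1), a product of simple waves of one kind is simple or slow. By (T1), a simple wave of kind $(\nu,i)$ with $\nu\neq0$ has only shifts with index $i$. So shifts of simple waves are simple. Responses and multiplication by slow functions do not change the kind.

Any other wave must therefore start from a product of simple waves of different kinds, in a zone $\nu\ne0$. Such a product has degree at least $4$. Up to degree $6$, only four types arise.
\begin{itemize}
\item[(a)] Products of two kinds. Here $\nabla\varphi\approx jp_i+j'p_{i'}$ with $i\ne i'$ and $jj'\ne0$. They are non-critical by (T1).
\item[(b)] Products of three kinds. They have degree $6$, and each factor has degree $2$. They lie in a zone $\nu=\pm1$ and have phase $\Psi_{\nu,\varsigma}(t,x-\nu x_*)$.
\item[(c)] Shifts of waves of type (a), and shifts of those. By (T1) they have the third index $l\notin\{i,i'\}$, and $\nabla\varphi\approx\pm p_l$. They are non-critical, of degree at least $5$.
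\item[(d)] Products of a wave of type (c) and degree $5$ with a wave of degree $1$. They have degree $6$ and lie in zone $0$. Their phase is $\Psi_{\nu,\varsigma}(t,x-\nu x_l)$, where $\nu=\pm1$ is the zone in which the product of type (a) was formed.
\end{itemize}

Only (b) and (d) can be critical. Consider a point of the support of such a wave at which $|\nabla\varphi|\le\delta_0$. After possibly replacing $\varsigma$ by $-\varsigma$, the hypothesis of (P2) holds there. So the point lies in a translate of one of finitely many balls, on which $\nabla\varphi$ is a diffeomorphism. This gives the bound on the measure of the support of $S_j$. Together with \eqref{alone}, it also gives the splitting $S_j=S^++S^-+S'$.

\smallskip
\emph{Step 3: sizes.} Along the chains that lead to (b) and (d), rules (O1) and (O3) give the following sizes.
\[
\begin{array}{c|c|c|c}
\text{degree}&\text{zone}&\text{term in }\cF_N&\text{term in }W\text{ and in }|a+W|^2\\ \hline
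1&0&\epsilon&\epsilon N^{-2}\\
2&\pm1&\epsilon^2N^{-2}&\epsilon^2N^{-4}\\
4,\text{ type (a)}&\pm1&\epsilon^4N^{-6}&\epsilon^4N^{-8}\\
5,\text{ type (c)}&0&\epsilon^5N^{-8}&\epsilon^5N^{-10}
\end{array}
\]
Hence the terms of type (b) have size $O(\epsilon^6N^{-10})$. So do those of type (d), with one exception. The derivative of $\cos(N\Lambda(\rho))$, multiplied by the density of degree $5$, has size $\epsilon^6N^{-9}=\sigma$.

The responses to (b) and (d) have size $O(\sigma/N)$ and $(\frac12-\delta)$-slow amplitudes. They have degree $6$, so at the next step they are only multiplied by slow functions or convolved with $K'$.

To estimate the convolution of $K'$ with a wave of type (b) or (d), split the wave with the cutoff $\vartheta$. The outer part is negligible by (O2). The inner part gives $O(\sigma N^{-(1/2-\delta)d})$, by the measure bound. This proves \eqref{expansion}.

\smallskip
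\emph{Step 4: the leading amplitude.} In this step all formulas hold with relative error $O(N^{-1/2})$. We write $q_i$ for the actual gradient of the $i$-th phase, which is close to $p_i$. The cutoffs $\beta$ and $\varkappa_i$ equal $1$ at the points involved. Put $\rho^\flat=|u^\flat|^2$.

Let $\phi$ be a component of a real potential, with phase gradient $q$. By (O1), it produces the component $-a\phi/(N^2|q|^2)$ of $W$. It therefore produces the component $-2\rho^\flat\phi/(N^2|q|^2)$ of the density.

For $i=1,2$, the ripple near $x_i$ thus creates the density $-\epsilon N^{-2}\rho^\flat|q_i|^{-2}e^{iN\Phi}$. Its shift is a potential near $x_*$,
\[
\phi_i=-\epsilon^2N^{-2}\big(\rho^\flat|\nabla\Phi|^{-2}e^{iN\Phi}\big)(t,x-b_i).
\]
The response to $\phi_i$ is $as_i$, where $s_i=-\phi_i/(N^2|q_i|^2)$. The response to $a(\phi_1s_2+\phi_2s_1)$ is $as_{12}$, where
\[
s_{12}=\frac{\phi_1\phi_2}{N^4|q_1+q_2|^2}\Big(\frac1{|q_1|^2}+\frac1{|q_2|^2}\Big).
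\]
The quadratic terms of $g$ contribute less, by a factor $N^{-2}$. So the component of the density with the sum of the two phases is
\[
\rho_{12}=2\rho^\flat(s_{12}+s_1s_2)=\frac{2\rho^\flat\phi_1\phi_2}{N^4}\cdot\frac{|q_1|^2+|q_2|^2+|q_1+q_2|^2}{|q_1|^2|q_2|^2|q_1+q_2|^2}.
\]

Its gradient $q_1+q_2$ is close to $-p_3$. So it is shifted by $-b_3$, and creates near $x_3$ the density
\[
\rho_3=-2\epsilon N^{-2}|q_1+q_2|^{-2}\rho^\flat\,\rho_{12}(t,x+b_3).
\]
Finally, the derivative of the ripple gives the term $-\epsilon N\Lambda'\sin(N\Phi)\rho_3\,a$. Its component with phase $\Psi(t,x-x_3)$ is
\[
\tfrac i2\,\epsilon N\Lambda'\,u^\flat\rho_3\,e^{iN\Phi}.
\]
This has size $\sigma$. No factor in it vanishes, because $\rho^\flat\gtrsim1$ near each $x_i$ and, by \eqref{farpoint}, near $x_*+y_*(t)$. The opposite phase is treated in the same way.

The leading terms of degrees $1,2,4,5$ are present in $W_j$ from $j=1,2,3,4$ on, respectively. Hence the computation is valid for all $j\ge4$.
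\end{proof}

\section{Emission of Radiation}\label{sec:emission}

\subsection{A local estimate}
Let
\[
\|F\|_{\ul,I}=\sup_y\|F\|_{L^2(I\times B(y,1))} .
\]
We use an inequality of H\"ormander \cite[Section 10.3]{Hor}. For a constant coefficient operator $P(D)$, and $F$ supported in a ball of fixed radius, $\|F\|_{L^2}\lesssim\|\widehat{P(D)F}/\tilde P\|_{L^2}$. Here $\tilde P^2=\sum_\alpha|\partial^\alpha P|^2$. For $\cP$ this gives
\begin{equation}\label{hor}
\|F\|_{L^2}\lesssim\big\|(1+|\xi|^2+|\tau|)^{-1/2}\widehat{\cP F}\big\|_{L^2}.
\end{equation}

\begin{lemma}\label{lem:local}
Let $v$ be bounded on $\R^{1+d}$ and equal to $u$ for $x$ outside a fixed ball. Suppose that on $I\times\R^d$
\[
\cP v=A+E+S,
\]
where $A$ is $\theta$-slow, $E$ and $S$ are bounded, and $S$ is supported in a fixed ball. Let $\frac15\le\theta<\theta'<\frac14$ and $r=(1-\Pi_{\theta'})v$. Then, on any interval $I'\Subset I$,
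\begin{equation}\label{local}
\|r\|_{\ul,I'}\lesssim N^{-1/10}\|E\|_{\ul,I}+\|S\|_{L^2(I;H^{-1})}+\sigma N^{-d}.
\end{equation}
Moreover, there is $R$ such that, for $I''\Subset I'$,
\begin{equation}\label{extgrad}
\|1_{|x|\ge R}\nabla r\|_{\ul,I''}\lesssim N^\delta\|r\|_{\ul,I'}+\sigma N^{-d}.
\end{equation}
\end{lemma}

\begin{proof}
The kernel of $\Pi_{\theta'}$ is $O(N^{-\infty})$ away from the origin. By (R2), the spatial derivatives of $r$ up to any prescribed order $M$ are therefore bounded in the $\ul$ norm outside a ball. By interpolation, the left side of \eqref{extgrad} is
\[
O\big(N^\delta\|r\|_{\ul,I'}+N^{-\delta(M-1)}\big).
\]
Taking $M$ large gives \eqref{extgrad}.

Since $\theta'>\theta$, we have $\cP r=(1-\Pi_{\theta'})(E+S)+O(N^{-\infty})$ in the interior of $I$. Let $\zeta(t)$ be a cutoff supported in $I$. Let $\chi(x)$ be either a cutoff equal to $1$ on $|x|\le R+10$, or a unit bump function supported in $|x|\ge R$. In both cases $\nabla\chi$ is supported in $|x|\ge R$. We apply \eqref{hor} to $\zeta\chi r$, for which
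\[
\cP(\zeta\chi r)=\zeta\chi\,\cP r+i\zeta'\chi r+\zeta[\Delta,\chi]r .
\]
Each term on the right is a fixed test function times a function with frequencies $|(\tau,\xi)|\ge N^{\theta'}$. So its Fourier transform is $O(N^{-\infty})$ for $|(\tau,\xi)|\le N^{\theta'}/2$. Elsewhere the weight in \eqref{hor} is $O(N^{-1/10})$. For the term containing $S$, we bound the weight by $\la\xi\ra^{-1}$ instead.

With \eqref{extgrad}, we obtain for any intervals $I_1\Subset I_2\Subset I$
\[
\|r\|_{\ul,I_1}\lesssim N^{-1/10}\|E\|_{\ul,I}+\|S\|_{L^2(I;H^{-1})}+N^{-1/10+\delta}\|r\|_{\ul,I_2}+\sigma N^{-d}.
\]
Since $r$ is bounded, finitely many iterations over nested intervals give \eqref{local}.
\end{proof}

\subsection{The solution follows the expansion}
By the Sobolev embedding $L^{2d/(d+2)}\subset H^{-1}$ and the bound on the support of $S_j$,
\begin{equation}\label{sigma1}
\|S_j\|_{L^2(I;H^{-1})}\lesssim\sigma_1:=\sigma N^{-(1/2-\delta)(d+2)/2}.
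\end{equation}
The error term in \eqref{expansion} is also $O(\sigma_1)$.

We construct decompositions $u=a_j+W_j+r_j$ on shrinking intervals. Start from $a_0=u^\flat$ and $W_0=0$. Given the $j$-th one, take $W_{j+1}$ from Proposition \ref{prop:exp}. Multiply it by a time cutoff, which equals $1$ on a smaller interval, and put $v_{j+1}=u-W_{j+1}$. The maps $\cF_N$ are uniformly Lipschitz in the $\ul$ norm on sets of bounded functions. Hence, on the smaller interval,
\begin{equation}\label{veq}
\cP v_{j+1}=\text{slow}+S_j+E_j,\qquad\|E_j\|_\ul\lesssim\|r_j\|_\ul+\sigma_1 .
\end{equation}
Choose $\theta_{j+1}<\frac14$ larger than the exponent of the slow term in \eqref{veq}, and set
\[
a_{j+1}=\Pi_{\theta_{j+1}}v_{j+1},\qquad r_{j+1}=v_{j+1}-a_{j+1}.
\]
By \eqref{moll} and Bernstein's inequality, $N^2(a_{j+1}-u^\flat)$ is slow. So the construction can be continued. Lemma \ref{lem:local} and \eqref{sigma1} give
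\[
\|r_{j+1}\|_\ul\lesssim N^{-1/10}\|r_j\|_\ul+\sigma_1 .
\]
After a number of steps that depends only on $k$ and $d$, we reach $j\ge4$ with
\begin{equation}\label{small}
\|E_j\|_\ul+\|r_{j+1}\|_\ul\lesssim\sigma_1 .
\end{equation}
We fix this $j$ and drop it from the notation.

\subsection{Upper bound for the emitted wave}
Choose the sign in $\varphi=\pm\Psi(t,x-x_3)$ so that
\[
\omega(t):=\partial_t\varphi\big(t,x_3+y_*(t)\big)<0 .
\]
Then $|\omega|\simeq1$ on $I$. Take a real $m\in C_c^\infty(\R^d\setminus\{0\})$ which equals $1$ near all the spheres $|\xi|^2=|\omega(t)|$. Define
\[
\cE F=m(D/\sqrt N)\int e^{-it\Delta}F(t)\,dt .
\]
For $F$ supported in a fixed compact set, $\cE$ has three properties:
\begin{itemize}
\item $\cE\cP F=0$;
\item $\|\cE F\|_{L^2}=O(N^{-\infty})$ if $F$ is slow;
\item $\|\cE F\|_{L^2}\lesssim N^{-1/4}\|F\|_{L^2}$, by the dual of \eqref{kato}.
\end{itemize}
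Let $\zeta\not\equiv0$ be a time cutoff, and let $\chi=1$ on a large ball. Apply $\cE$ to $\cP(\zeta\chi v)$, and use \eqref{veq} and $v=a+r$. By \eqref{small} and \eqref{extgrad},
\begin{equation}\label{upper}
\|\cE(\zeta S)\|_{L^2}\lesssim N^{-1/4+\delta}\sigma_1=o\big(\sigma N^{-d/4-1/2}\big).
\end{equation}

\subsection{Lower bound for the emitted wave}
Write $\zeta S=T_0+T_1+T_2$. Here $T_0$ is the term $\zeta S^\pm$ with phase $\varphi$, $T_1$ is the one with phase $-\varphi$, and $T_2=\zeta S'$. On the support of $T_1$, the time derivative of $-N\varphi+t|\xi|^2$ is $\gtrsim N$. So $\cE T_1=O(N^{-\infty})$.

We claim that
\begin{equation}\label{lower}
\|\cE T_0\|_{L^2}^2\simeq\Sigma:=\sigma^2N^{-d/2-1},\qquad\la\cE T_2,\cE T_0\ra=o(\Sigma).
\end{equation}
For $l=0,2$,
\[
\la\cE T_l,\cE T_0\ra=\iint\big\la m^2(D/\sqrt N)e^{i\tau\Delta}T_l(t-\tau),T_0(t)\big\ra\,d\tau\,dt .
\]
The operator here maps $L^1$ to $L^\infty$ with norm $\lesssim\min(N^{d/2},|\tau|^{-d/2})$. Also $\|T_l(t)\|_{L^1}\lesssim\sigma N^{-d/2+d\delta}$.

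Put $\ell=N^{-3/4}$. Insert the factor $\Theta(\tau/\ell)$, where $\Theta\in C_c^\infty(\R)$ is even and equals $1$ near $0$. The error is
\[
O\big(\sigma^2N^{-d+2d\delta}\ell^{1-d/2}\big)=O\big(\Sigma N^{-(d-2)/8+2d\delta}\big)=o(\Sigma).
\]
For $|\tau|\lesssim\ell$, the kernel of the operator is $O(N^{-\infty})$ at distances $\gtrsim1$, since $\ell\sqrt N\to0$. This proves the second claim in \eqref{lower}.

For $l=0$ we freeze the source. For $|\tau|\lesssim\ell$ we have $\partial_t\varphi=\omega(t)+O(N^{-1/2+\delta})$ on the support of $T_0(t-\tau)$. Hence
\[
\big\|T_0(t-\tau)-e^{-iN\omega(t)\tau}T_0(t)\big\|_{L^1}\lesssim\ell N^{1/2+\delta}\cdot\sigma N^{-d/2+d\delta}.
\]
The resulting error is $O(\Sigma N^{-1/4+(2d+1)\delta})=o(\Sigma)$. By Plancherel's theorem,
\[
\|\cE T_0\|_{L^2}^2=\frac1{(2\pi)^d}\iint m^2(\xi/\sqrt N)\,\ell\,\widehat\Theta\big(\ell(|\xi|^2+N\omega(t))\big)\,|\widehat{T_0}(t,\xi)|^2\,d\xi\,dt+o(\Sigma),
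\]
where $\widehat{T_0}$ is the Fourier transform in $x$.

We evaluate $\widehat{T_0}$ by stationary phase at the non-degenerate critical point $x_3+y_*(t)$. The error $O(N^{-1/2})$ in the amplitude contributes $o(\sigma N^{-d/2})$. Uniformly for $|\xi|\lesssim\sqrt N$, we get
\[
|\widehat{T_0}(t,\xi)|^2=\sigma^2\Big(\frac{2\pi}N\Big)^d\Big(\frac{|\zeta(t)A_0^\pm|^2}{|\det D^2\varphi|}+o(1)\Big),
\]
with $A_0^\pm$ and $D^2\varphi$ taken at the critical point.

The function $\ell\widehat\Theta(\ell\,\cdot)$ has integral $2\pi$, is bounded in $L^1$, and has width $1/\ell=o(N)$. Therefore
\[
\int m^2(\xi/\sqrt N)\,\ell\,\widehat\Theta\big(\ell(|\xi|^2+N\omega)\big)\,d\xi=\big(c_d|\omega|^{d/2-1}+o(1)\big)N^{d/2-1},\qquad c_d>0 .
\]
The same integral with $|\widehat\Theta|$ is $O(N^{d/2-1})$. Since $|A_0^\pm|\gtrsim1$, the first claim in \eqref{lower} follows.

\begin{proof}[Proof of Proposition \ref{prop:main}]
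Pair $\cE(\zeta S)$ with $\cE T_0$. By \eqref{lower},
\[
\|\cE(\zeta S)\|_{L^2}\gtrsim\Sigma^{1/2}=\sigma N^{-d/4-1/2}.
\]
For large $N$ this contradicts \eqref{upper}.
\end{proof}

\section{Rigidity}\label{sec:rig}

\begin{proof}[Proof of Theorem \ref{thm:rig}]
Let $u\not\equiv0$ be non-radiative. It is bounded, by assumption (A) or by Proposition \ref{prop:bounded}. So it is smooth, and Proposition \ref{prop:main} provides a vector $v(t)$ for each $t$.

\emph{Step 1: the density moves with constant velocity.} At each time, the values of $\nabla\rho$ span $\R^d$, because $\rho$ is nonzero and decays. So $v(t)$ is locally determined by $d$ fixed points at which the gradients are independent. In particular it is smooth.

The smooth function $w=\partial_t\rho+v\cdot\nabla\rho$ vanishes on the open set $\{\nabla\rho\ne0\}\subset\R^{1+d}$. In the interior of the complement, $\nabla w=0$. Hence $\nabla w=0$ everywhere, and so $w\equiv0$.

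Comparing with the continuity equation gives
\[
\nabla\cdot\big(v\rho-2\Imag(\bar u\nabla u)\big)=0 .
\]
Test this with $x\chi(x/R)$ and let $R\to\infty$. We get $v\int\rho=2\Imag\int\bar u\nabla u$. By conservation of mass and momentum, $v$ is constant. After a Galilean boost, $\rho$ does not depend on $t$.

\emph{Step 2: a single frequency.} Now $u(t)=e^{-itH}u(0)$, where
\[
H=-\Delta+V,\qquad V=g(\rho)+K*\rho\in L^1\cap C_b^\infty .
\]
Since $|u(t)|$ is independent of $t$, the RAGE theorem shows that $u(0)$ lies in the pure point subspace of $H$. By Koch and Tataru \cite{KT}, a Schr\"odinger operator with potential in $L^{(d+1)/2}$ has no positive eigenvalues. Hence
\[
u(t)=\sum_je^{i\omega_jt}\phi_j,
\]
with eigenfunctions $\phi_j\ne0$ and distinct frequencies $\omega_j\in[0,\|V\|_{L^\infty}]$.

Because the frequencies are bounded, for each $x$ the function $t\mapsto u(t,x)$ is entire and of exponential type. It satisfies $u(t,x)\overline{u(\bar t,x)}=\rho(x)$ for all complex $t$. If $\rho(x)\neq0$ it has no zeros, so it equals $u(0,x)e^{i\omega(x)t}$.

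Averaging in time, we see that at each $x$ at most one $\phi_j(x)$ is nonzero. An eigenfunction cannot vanish on an open set, so the sum has one term. Undoing the boost gives \eqref{soliton}, with $\omega\ge0$.
\end{proof}

\section{Soliton Resolution}\label{sec:res}

\begin{proof}[Proof of Theorem \ref{thm:res}]
Let $u_+$ be as in Lemma \ref{lem:limits}. By that lemma and Theorem \ref{thm:rig}, every nonzero limit of translates $u(t_n+\cdot,x_n+\cdot)$ is a soliton with $\omega\ge0$. These limits are uniformly bounded in $L^\infty$, by (A) or by Proposition \ref{prop:bounded}.

\emph{Step 1: a lower bound for the mass.} Let $Q$ be the profile of such a soliton, and put $V=g(|Q|^2)+K*|Q|^2$. By \eqref{soliton} and Sobolev's inequality,
\[
\|\nabla Q\|_{L^2}^2\le-\int V|Q|^2\lesssim\|V\|_{L^{d/2}}\|\nabla Q\|_{L^2}^2 .
\]
Since $\|V\|_{L^{d/2}}\lesssim\|Q\|_{L^d}^2\lesssim\|Q\|_{L^2}^{4/d}$, the mass of $Q$ is at least a constant $m_0>0$.

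\emph{Step 2: extraction of the solitons.} Given $t_n\to\infty$, we select sequences $x_n^1,x_n^2,\dots$ one at a time, passing to subsequences. Each must separate from the previous ones and give a nonzero limit $R_j$. By Step 1, the process stops after $J\le J_0:=\lfloor\|u(0)\|_{L^2}^2/m_0\rfloor$ steps.

We claim that for every bounded sequence $s_n$,
\begin{equation}\label{Lp}
u(t_n+s_n)-\sum_{j=1}^JR_j(s_n,\cdot-x_n^j)\to0\quad\text{in }L^p,\qquad2<p<\frac{2d}{d-2}.
\end{equation}
Otherwise, by Lions' vanishing lemma \cite{Lions}, the difference has $L^2$ norm bounded below on some balls $B(x_n,1)$, along a subsequence. The difference tends to zero in $L^2_{loc}$ around each $x_n^j$. So $x_n$ separates from all the $x_n^j$ and gives a new nonzero limit, which is a contradiction. Since $e^{it_n\Delta}u_+\to0$ in $L^p$, part 1 follows.

\emph{Step 3: convergence of the nonlinearity.} From now on $d\ge5$, so we are in case (A) or (C). Put
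\[
F_n(s)=\cF(u(t_n+s)),\qquad F^j(s)=\cF(R_j(s)).
\]
On the range of $u$, the derivative of $z\mapsto g(|z|^2)z$ is Lipschitz and $O(\min(|z|^2,1))$. Hence $F_n$ and $F^j$ are bounded in $W^{1,1}\cap H^1$. We claim that for every $T$,
\begin{equation}\label{Fconv}
F_n-\sum_jF^j(\cdot,\cdot-x_n^j)\to0\quad\text{in }L^2([-T,T];W^{1,1}).
\end{equation}

By \eqref{kato} and Duhamel's formula, the translates of $u$ are bounded in $L^2([-T,T];H^{3/2}_{loc})$. So they converge to $R_j$ in $L^2([-T,T];H^1_{loc})$. This gives \eqref{Fconv} on each ball $B(x_n^j,R)$.

Note that \eqref{Lp} holds with $p=3$; in case (A) this follows by interpolation with the $L^\infty$ bound. So, outside the balls, $u$ is small in $L^3$ when $R$ and then $n$ are large. There $\min(|u|^2,1)$ is small in $L^2$, and $K*|u|^2$ is small in $H^1$. Since $u$ is bounded in $H^1$, $F_n$ is small in $W^{1,1}$ on this set. This proves \eqref{Fconv}.

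\emph{Step 4: convergence in $H^1$.} Let $v_n=u(t_n)-e^{it_n\Delta}u_+$. It has two representations,
\[
v_n=i\int_0^\infty e^{-is\Delta}F_n(s)\,ds=e^{it_n\Delta}(u(0)-u_+)-i\int_{-t_n}^0e^{-is'\Delta}F_n(s')\,ds' .
\]
We pair them in $H^1$. Since $e^{-it_n\Delta}v_n\rightharpoonup0$, the free term contributes $o(1)$. Therefore
\[
\|v_n\|_{H^1}^2=-\int_{-t_n}^0\int_0^\infty\big\la e^{i(s'-s)\Delta}F_n(s),F_n(s')\big\ra_{H^1}\,ds\,ds'+o(1).
\]
The integrand is $O(\la s-s'\ra^{-d/2})$. This is integrable over the quadrant $s>0>s'$, because $d\ge5$.

On compact subsets of the open quadrant, \eqref{Fconv} and the dispersive estimate allow us to replace $F_n$ by $\sum_jF^j(\cdot,\cdot-x_n^j)$. The cross terms tend to zero, since the centers separate. By \eqref{duhamel}, the $j$-th diagonal term over the whole quadrant equals $\|R_j(0)\|_{H^1}^2$. Thus
\[
\|v_n\|_{H^1}^2\to\sum_j\|R_j(0)\|_{H^1}^2 .
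\]
Finally $v_n(\cdot+x_n^j)\rightharpoonup R_j(0)$ for each $j$. Hence
\[
\|\varepsilon_n\|_{H^1}^2=\|v_n\|_{H^1}^2-\sum_j\|R_j(0)\|_{H^1}^2+o(1)\to0 .\qedhere
\]
\end{proof}

\appendix
\section{Boundedness in dimensions three and five}\label{app}

\begin{proposition}\label{prop:bounded}
In cases {\rm(B)} and {\rm(C)}, a non-radiative solution is bounded in $L^\infty(\R^{1+d})$, by a constant that depends only on the equation and on the $H^1$ bound.
\end{proposition}

\begin{proof}
We first show that
\begin{equation}\label{Fbound}
\cF(u)\text{ is bounded in }W^{(d-1)/2,\,2d/(d+2)} .
\end{equation}
In case (B) this follows from H\"older's inequality and $H^1\subset L^6$.

In case (C), let $v=u(\cdot+\tau)-u$ be a time difference. Write $\cP v=F_1+F_2$, where
\[
F_2=\big(K*(\rho(\cdot+\tau)-\rho)\big)u(\cdot+\tau).
\]
By the continuity equation, $F_2$ is $O(|\tau|)$ in $L^\infty_t(L^1\cap L^2)$. So $\|\cG_+F_2\|_X\lesssim|\tau|$, by the $L^2$ and dispersive estimates.

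The functions $\min(|u|,1)$ and $(\la\cdot\ra^{-6}*\rho)^{1/2}$ are bounded multiples of elements of $\cW$. Hence $|F_1|\lesssim w^2|v|$ for some $w\in\cW$. Also $\|P_{\le\lambda}v\|_X\lesssim\lambda|\tau|$, because $\partial_tu$ is bounded in $H^{-1}$. By \eqref{duhamel} and Lemma \ref{lem:linear},
\[
\|v\|_X\lesssim\lambda^{-c_0}\|v\|_X+\lambda|\tau| .
\]
Taking $\lambda$ large gives $\|v\|_X\lesssim|\tau|$.

Thus $\cP v$ is $O(|\tau|)$ in $L^1_t(L^1\cap L^2)$ on every unit time interval. Pairing the two formulas in \eqref{duhamel}, as in Step 4 above, gives
\[
\|v(t)\|_{L^2}^2\lesssim\tau^2\sum_{j,j'\ge0}\la j+j'\ra^{-5/2}\lesssim\tau^2 .
\]
So $\partial_tu$ is bounded in $L^2$, and by the equation $u$ is bounded in $H^2$. Both $\min(|u|^2,1)|D^2u|$ and $|\nabla u|^2$ are then bounded in $L^{10/7}$. The convolution term is harmless, so \eqref{Fbound} holds.

In both cases, Bernstein's inequality, the dispersive estimate and \eqref{Fbound} give
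\begin{align*}
\|e^{it\Delta}P_\lambda\cF(u(s))\|_{L^\infty}&\lesssim\lambda^{(d-2)/2}\min(\lambda^2,|t|^{-1})\|P_\lambda\cF(u(s))\|_{L^{2d/(d+2)}}\\
&\lesssim\lambda^{-1/2}\min(\lambda^2,|t|^{-1}).
\end{align*}
For $|t|\le1$ the sum over $\lambda$ is $O(|t|^{-3/4})$. For $|t|\ge1$, the $L^1$ bound gives $\|e^{it\Delta}\cF(u(s))\|_{L^\infty}\lesssim|t|^{-d/2}$. Both bounds are integrable, so \eqref{duhamel} completes the proof.
\end{proof}

\end{document}
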